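\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\ee}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\inj}{\hat{\otimes}_\varepsilon}

\begin{document}

\title[Lipschitz rigidity of subspaces of $c_0$]{Lipschitz rigidity of subspaces of $c_0$ and Szlenk power type one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if $X$ is a subspace of $c_0$ with the metric approximation property, then every Banach space Lipschitz isomorphic to $X$ is linearly isomorphic to $X$. In particular, every $c_0$-sum of finite dimensional spaces is determined by its Lipschitz structure. The case $X=c_0$ is the theorem of Godefroy, Kalton, and Lancien. The main tool is a complementation theorem for spaces with unconditional structure and Szlenk power type one. As further applications, we show that certain injective tensor products and non-reflexive Orlicz sequence spaces are determined by their Lipschitz structure.
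\end{abstract}

\maketitle

\section{Introduction}

The Szlenk index \cite{Szlenk} began as a linear invariant, and its behavior under linear operations is now well understood. For example, Causey \cite{Causey} computed it for convex hulls and injective tensor products. Since the work of Godefroy, Kalton, and Lancien \cite{GKL,GKL2}, it has also been a tool of the non-linear theory. A basic problem there is to decide which spaces $X$ are \emph{determined by their Lipschitz structure}, meaning that every Banach space which is the image of $X$ under a bi-Lipschitz bijection is linearly isomorphic to $X$. Recent preprints \cite{OpenAI,Tanaka} show that separability does not suffice.

Heinrich and Mankiewicz \cite{HM} obtained positive results, for instance for $\ell_p$ and $L_p$ with $1<p<\infty$, by differentiation. Their method needs the Radon-Nikod\'ym property. Using the Gorelik principle instead, Godefroy, Kalton, and Lancien \cite{GKL} proved that a space Lipschitz isomorphic to a subspace $X$ of $c_0$ is linearly isomorphic to \emph{some} subspace of $c_0$. When $X=c_0$, the theory of $\mathcal{L}_\infty$-spaces identifies that subspace. Dutrieux \cite{Dutrieux} proved a similar stability theorem for quotients of $c_0$, assuming that the dual has the approximation property. We know of no infinite dimensional subspace of $c_0$, apart from the isomorphs of $c_0$, which was previously shown to be determined by its Lipschitz structure. Moreover, Kalton \cite{Kalton} found uniformly homeomorphic subspaces of $c_0$ which are not isomorphic. The purpose of this paper is to prove that every subspace of $c_0$ with the metric approximation property is determined by its Lipschitz structure.

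We recall the definitions. All Banach spaces are real, subspaces are closed, operators are bounded and linear, and $\approx$ denotes linear isomorphism. For a $w^*$-compact set $K\subset X^*$ and $\ee>0$, the set $s_\ee(K)$ is obtained by deleting from $K$ all relatively $w^*$-open subsets of diameter at most $\ee$. We write $Sz_\ee(X)$ for the least ordinal number of iterations of $s_\ee$ which exhausts $B_{X^*}$. A separable space $X$ has \emph{Szlenk power type one} if these ordinals are finite and $Sz_\ee(X)=O(\ee^{-q})$ for every $q>1$. Examples are the subspaces of $c_0$ and Tsirelson's original space.

An \emph{approximating sequence} on $X$ is a sequence $(K_n)$ of finite rank operators such that $K_n\to I_X$ and $K_n^*\to I_{X^*}$ strongly. We put $K_n=0$ for $n\leqslant 0$ and $\Delta_n=K_n-K_{n-1}$. The sequence is \emph{unconditional} if the finite sums $\sum a_n\Delta_n$ with $|a_n|\leqslant 1$ are uniformly bounded. It is \emph{commuting} if $K_mK_n=K_nK_m=K_n$ whenever $m>n$. Our main tool applies, in particular, to every space of Szlenk power type one with an unconditional finite dimensional decomposition (FDD).

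\begin{theorem}\label{tool}
Suppose that $X$ has Szlenk power type one and an unconditional approximating sequence. If a Banach space $Y$ is Lipschitz isomorphic to $X$, then $Y$ has an unconditional approximating sequence, and each of $X,Y$ is isomorphic to a complemented subspace of the other.
\end{theorem}

A subspace of $c_0$ need not be isomorphic to its square, so the decomposition method does not turn this conclusion into an isomorphism. We show instead that a complement of $Y$ in $X$ reappears infinitely often inside $Y$. This gives the principal result of the paper.

\begin{theorem}\label{main}
Let $X$ be a subspace of $c_0$ with the metric approximation property, or equivalently, such that $X^*$ has the approximation property. Then $X$ is determined by its Lipschitz structure. In particular, this holds for $(\oplus_n E_n)_{c_0}$ whenever the spaces $E_n$ are finite dimensional.
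\end{theorem}

Thus $(\oplus_n\ell_p^n)_{c_0}$, the $c_0$-sum of the matrix algebras, and all subspaces of $c_0$ with a shrinking basis are determined by their Lipschitz structure. The next two results include spaces which do not embed into $c_0$. We write $X\inj Y$ for the injective tensor product.

\begin{theorem}\label{tensor}
The following spaces are determined by their Lipschitz structure.
\begin{enumerate}[(i)]
\item $X_1\inj X_2$, where $X_1,X_2$ are subspaces of $c_0$ with the metric approximation property.
\item $c_0\inj E=c_0(E)$, where $E$ has Szlenk power type one and an unconditional FDD.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{orlicz}
Let $M$ be a non-degenerate Orlicz function with $M(1)=1$. Suppose that for every $p<\infty$ there is $C_p$ such that $M(st)\leqslant C_pt^pM(s)$ for $0<s,t\leqslant 1$. Then the Orlicz sequence space $h_M$ is determined by its Lipschitz structure.
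\end{theorem}

For example, one may take $M(t)=e^{-1/t}$ for small $t$.

The proofs do not use the Gorelik principle. They start from the Fr\'echet differentiability theorem of Lindenstrauss and Preiss \cite{LP}, which yields embeddings of $Y^*$ into $X^*$. These need not be $w^*$-continuous, but their averages over a generic surface are. We use the averages to transfer unconditional structure to $Y$, and then use that structure to make a single embedding $w^*$-continuous.

Two questions are left open. We do not know whether the approximation hypothesis can be removed from Theorem \ref{main}. Without it we obtain only that $Y^*$ is isomorphic to a complemented subspace of $X^*$ (Lemma \ref{derivative}). We also do not know whether $X\approx Y$ always holds in Theorem \ref{tool}.

\section{Proofs of Theorems \ref{main} and \ref{tensor}}

We begin with the known facts that we need.

\begin{proposition}\label{facts}
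\begin{enumerate}[(i)]
\item A separable space $X$ has Szlenk power type one if and only if $X^*$ is separable and for each $1<p<\infty$ there are an equivalent norm and a constant $C\geqslant 1$ such that
\begin{equation}\label{smooth}
\limsup_n\|x+z_n\|^p\leqslant \|x\|^p+C\limsup_n\|z_n\|^p
\end{equation}
for every $x\in X$ and every weakly null sequence $(z_n)$. In particular, the property passes to subspaces.
\item If $X^*$ is separable and $Y$ is Lipschitz isomorphic to $X$, then $Y^*$ is separable.
\item A subspace of $c_0$ has the metric approximation property if and only if its dual has the approximation property. In this case it has an approximating sequence.
\item If $X^*$ is separable, the partial sum projections of an unconditional FDD of $X$ form an unconditional approximating sequence.
\item An infinite dimensional complemented subspace of an $L_1$-space which embeds into a separable dual is isomorphic to $\ell_1$.
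\item Infinite dimensional complemented subspaces of $c_0$ are isomorphic to $c_0$, and every copy of $c_0$ in a separable space is complemented.
\end{enumerate}
\end{proposition}

Item $(i)$ follows from the renorming theorems of \cite{GKL2}, and $(ii)$ is contained in \cite[Theorem 3.18]{BJLPS}. For $(iii)$ see \cite{GS,Casazza}. Item $(v)$ is the Lewis-Stegall theorem \cite{LS}. Items $(iv)$ and $(vi)$ are classical results of James, Pe\l czy\'nski, and Sobczyk; see \cite{LT}.

We next state two lemmas. They are proved in Sections \ref{diff} and \ref{tech}, and Theorem \ref{tool} is proved in Section \ref{prooftool}. Throughout, $\Omega=[0,1]^\nn$ carries the product Lebesgue measure $\mu$. Operator valued functions are called measurable if they are measurable in the strong operator topology. Recall that a $w^*$-measurable function into a separable dual is Bochner measurable.

\begin{lemma}\label{derivative}
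Let $X$ have Szlenk power type one, and let $f:X\to Y$ be a bijection such that $f$ and $f^{-1}$ are $L$-Lipschitz. There is a measurable family of operators $T_t:Y^*\to X^*$, $t\in\Omega$, with $\|T_t\|\leqslant L$, which has the following property.

Given a countable set $\mathcal{F}$ of bounded, measurable, non-negative functions on $\Omega$, there exist $t_0\in\Omega$, an operator $R:X^*\to Y^*$, and random pairs $(\tau_j,B_j)$, $j\in\nn$, where $\tau_j\in\Omega$ and $B_j:Y\to X$ is an operator of norm at most $L$, such that with $T=T_{t_0}$,
\begin{enumerate}[(i)]
\item $RT=I_{Y^*}$,
\item for every finite rank operator $H$ on $Y$ and every $x^*\in X^*$,
$$\E\bigl[T_{\tau_j}(I-H^*)B_j^*x^*\bigr]\underset{w^*}{\to}x^*-TH^*Rx^*,$$
\item $\limsup_j\E\varphi(\tau_j)\leqslant 2\varphi(t_0)$ for every $\varphi\in\mathcal{F}$.
\end{enumerate}
\end{lemma}

Suppose that $(K_n)$ is an approximating sequence on $Z$ and $u$ is an operator on $Z^*$. Then $\Delta_m^*u\Delta_n^*$ is $w^*$-continuous, since $\Delta_n^*$ is $w^*$-to-norm continuous. We let $u_{m,n}$ be the finite rank operator on $Z$ such that $u_{m,n}^*=\Delta_m^*u\Delta_n^*$.

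\begin{lemma}\label{linear}
Let $Z_1,\ldots,Z_d$ have unconditional approximating sequences, let $Z=\oplus_i Z_i$, and let $\mathcal{U}$ be a finite set of operators on $Z^*$. Let $\mathcal{A}$ be the algebra generated by $\mathcal{U}$ and the coordinate projections of $Z^*$.
\begin{enumerate}[(i)]
\item The spaces $Z_i$ have commuting, unconditional approximating sequences whose direct sum $(K_n)$ satisfies $K_m^*uK_n^*=uK_n^*$ for all $m>n$ and $u\in\mathcal{U}$. These properties pass to subsequences.
\item For any such $(K_n)$, there are $0<\lambda<1$ and an operator $W$ on $Z$, leaving each $Z_i$ invariant, such that for $u\in\mathcal{A}$ the formula
\begin{equation}\label{hat}
\hat{u}=\sum_{k\in\mathbb{Z}}\lambda^k\Bigl(\sum_n u_{n-k,n}\Bigr)W
\end{equation}
defines an operator on $Z$. The inner sums converge strongly, the outer sum converges in norm, and for all sufficiently negative $k$ every term vanishes. The map $u\mapsto\hat{u}^*$ is an algebra homomorphism which fixes the coordinate projections.
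\end{enumerate}
\end{lemma}

We will use this lemma as follows. Let $X,Y$ be among the $Z_i$, and let $\mathcal{U}$ contain operators $T:Y^*\to X^*$ and $R:X^*\to Y^*$, extended by zero, with $RT=I_{Y^*}$. Then $\hat{T}:X\to Y$ and $\hat{R}:Y\to X$ satisfy $\hat{T}\hat{R}=I_Y$. Consequently
\begin{equation}\label{split}
X\approx Y\oplus A,\qquad\text{where } \Pi=I_{X^*}-TR,\quad P=\hat{\Pi}=I_X-\hat{R}\hat{T},\quad A=PX.
\end{equation}

\begin{lemma}\label{czero}
If $X$ embeds into $c_0$, then every approximating sequence on $X$ has a subsequence $(K_n)$ for which there is $C$ such that
\begin{equation}\label{upper}
\Bigl\|\sum_i(K_{b_i}-K_{a_i})x_i\Bigr\|\leqslant C\max_i\|x_i\|
\end{equation}
for all finite sequences $0\leqslant a_1<b_1\leqslant a_2<b_2\leqslant\ldots$ and $(x_i)\subset X$. This estimate passes to further subsequences and implies unconditionality.
\end{lemma}

\begin{proof}
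Assume $X\subset c_0$. The operators have finite rank and their adjoints converge strongly to the identity. So we may choose alternately the terms $K_n$ and projections $\pi_n$ of $c_0$ onto increasing initial sets of coordinates such that
$$\|(I-\pi_n)K_m\|\leqslant 2^{-n}\quad(m\leqslant n),\qquad \|\pi_n(I_X-K_m)\|\leqslant 2^{-n}\quad(m>n).$$
Put $\pi_n=0$ for $n\leqslant 0$. For $a<b$, the operator $K_b-K_a$ differs from $(\pi_b-\pi_{a-1})(K_b-K_a)$ by at most $2^{3-a}$ in norm. Each coordinate is in the support of at most two of the projections $\pi_{b_i}-\pi_{a_i-1}$, and \eqref{upper} follows. The last sentence is clear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $Y$ be Lipschitz isomorphic to $X$. By Proposition \ref{facts} and Lemma \ref{czero}, Theorem \ref{tool} applies. Thus $Y$ embeds into $c_0$ and has an unconditional approximating sequence. Take $T,R,\tau_j,B_j$ from Lemma \ref{derivative}. Apply Lemma \ref{linear}$(i)$ to $X\oplus Y$ and $\{T,R\}$, obtaining sequences $(K_n)$ on $X$ and $(H_n)$ on $Y$. After passing to a common subsequence, both satisfy \eqref{upper}. Now apply Lemma \ref{linear}$(ii)$, and let $\Pi,P,A$ be as in \eqref{split}. In this proof, $\Delta_n=K_n-K_{n-1}$ acts on $X$.

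It suffices to show that $c_0(A)$ is isomorphic to a complemented subspace of $Y$. Indeed, since $c_0(A)\oplus A\approx c_0(A)$, we then have $Y\approx Y\oplus A\approx X$.

Let $C_1=L(\sup_n\|\Delta_n\|)(1+\sup_n\|H_n\|)$. Let $\mathcal{S}_N$ be the norm closure of the set of operators
$$\beta(H_b-H_a)\alpha,\qquad b>a\geqslant N,\quad \alpha:X\to Y,\quad\beta:Y\to X,\quad \|\alpha\|,\|\beta\|\leqslant C_1.$$
We call the members of $\cap_N\mathcal{S}_N$ \emph{remote}.

\begin{claim}\label{convex}
Each $\Pi_{m,n}$ is a finite convex combination of remote operators.
\end{claim}

Let $\mathcal{E}$ be the finite dimensional space of all $u_{m,n}$, where $u$ is an operator on $X^*$. Fix $N>n$, so that $H_N^*R\Delta_n^*=R\Delta_n^*$. By Lemma \ref{derivative}$(ii)$,
\begin{equation}\label{average}
\Pi_{m,n}=\lim_j\E\Bigl[\bigl(T_{\tau_j}(I-H_N^*)B_j^*\bigr)_{m,n}\Bigr]\quad\text{in }\mathcal{E}.
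\end{equation}
Consider one value $(\tau,B)$ of $(\tau_j,B_j)$. For $b>N$,
$$\bigl(T_\tau(H_b^*-H_N^*)B^*\bigr)_{m,n}=\beta(H_b-H_N)\alpha,$$
where $\beta=\Delta_nB$ and $\alpha:X\to Y$ is defined by $\alpha^*=\Delta_m^*T_\tau H_{b+1}^*$. As $b\to\infty$, we have $H_b^*B^*\Delta_n^*\to B^*\Delta_n^*$ in norm. Hence the integrand in \eqref{average} takes its values in the compact set $\mathcal{E}\cap\mathcal{S}_N$, and $\Pi_{m,n}$ lies in the convex hull of this set. By Carath\'eodory's theorem, $1+\dim\mathcal{E}$ terms suffice for each $N$. The sets $\mathcal{E}\cap\mathcal{S}_N$ decrease, so compactness gives the claim.

\begin{claim}\label{diagonal}
If $(u_i)$ is a sequence of remote operators, then the diagonal operator $(x_i)\mapsto(u_ix_i)$ on $c_0(X)$ is a norm limit of operators which factor through $Y$.
\end{claim}

Given $\ee>0$, choose successively $a_i<b_i$ and $\alpha_i,\beta_i$ of norm at most $C_1$, with $a_1\geqslant 2$, $a_{i+1}>b_i+2$, and $\|u_i-\beta_i(H_{b_i}-H_{a_i})\alpha_i\|<\ee$. Define $U:c_0(X)\to Y$ and $V:Y\to c_0(X)$ by
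$$U(x_i)=\sum_i(H_{b_i}-H_{a_i})\alpha_ix_i,\qquad Vy=\bigl(\beta_i(H_{b_i+1}-H_{a_i-1})y\bigr)_i.$$
The operator $U$ is bounded by \eqref{upper}, and $Vy\in c_0(X)$ because $H_ny\to y$. Since $(H_n)$ is commuting, $(H_{b_i+1}-H_{a_i-1})(H_{b_l}-H_{a_l})$ equals $H_{b_i}-H_{a_i}$ if $l=i$, and $0$ otherwise. Thus $VU$ is diagonal with entries $\beta_i(H_{b_i}-H_{a_i})\alpha_i$. This proves the claim.

We now factor $P$ through such a diagonal operator. Choose $k_0$ such that the terms with $k<k_0$ vanish in formula \eqref{hat} for $P=\hat{\Pi}$. For $k\geqslant k_0$ and $n>\max\{k,0\}$, use Claim \ref{convex} to write
$$\Pi_{n-k,n}=\sum_l\theta_{knl}u_{knl}$$
as a finite convex combination of remote operators. Let $\Lambda$ be the countable set of all these triples $(k,n,l)$, and let $D$ be the diagonal operator on $c_0(\Lambda,X)$ with entries $u_{knl}$. Put $\Delta_n'=K_{n+1}-K_{n-2}$. Then $\Delta_n'\Delta_n=\Delta_n\Delta_n'=\Delta_n$, so $\Delta_n'\Pi_{m,n}\Delta_m'=\Pi_{m,n}$. Define
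$$\iota x=\bigl(\lambda^{k/2}\Delta'_{n-k}Wx\bigr)_{(k,n,l)\in\Lambda},\qquad \sigma(x_{knl})=\sum_k\lambda^{k/2}\sum_n\Delta_n'\Bigl(\sum_l\theta_{knl}x_{knl}\Bigr).$$
The operator $\iota$ maps $X$ into $c_0(\Lambda,X)$, because $\lambda<1$, $\Delta_m'\to0$ strongly, and each pair $(k,n)$ occurs with only finitely many $l$. The operator $\sigma:c_0(\Lambda,X)\to X$ is bounded, as we see by applying \eqref{upper} to each residue class of $n$ modulo $3$. By \eqref{hat}, $P=\sigma D\iota$.

The $c_0$-sum of countably many copies of $D$ is again a diagonal operator with remote entries. By Claim \ref{diagonal}, the projection $(x_i)\mapsto(Px_i)$ of $c_0(X)$ onto $c_0(A)$ is therefore a norm limit of operators which factor through $Y$. The same follows for the identity of $c_0(A)$. An operator close to the identity is invertible, so the identity of $c_0(A)$ itself factors through $Y$. This completes the proof.
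\end{proof}

\begin{proof}[Proof of Theorem \ref{tensor}]
$(i)$ The space $X_1\inj X_2$ is a subspace of $c_0\inj c_0=c_0$. Tensor products of finite rank contractions show that it has the metric approximation property. Apply Theorem \ref{main}.

$(ii)$ Let $X=c_0(E)$. If a norm on $E$ satisfies \eqref{smooth}, then so does the corresponding supremum norm on $X$, as one checks coordinatewise for finitely supported $x$. Hence $X$ has Szlenk power type one. It also has an unconditional FDD. If $Y$ is Lipschitz isomorphic to $X$, Theorem \ref{tool} gives $X\approx Y\oplus A$ and $Y\approx X\oplus A'$. Since $X\approx c_0(X)$, Pe\l czy\'nski's decomposition method applies:
$$X\approx c_0(Y)\oplus c_0(A)\approx X\oplus Y\approx X\oplus X\oplus A'\approx Y.\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{orlicz}}

Here we show that the complement $A$ is finite dimensional or isomorphic to $c_0$. Give $X=h_M$ the Luxemburg norm. Let $(e_k)$ be its unit vector basis and $(\pi_n)$ the basis projections.

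Fix $1<p<\infty$. If $x,z$ are disjointly supported, $\|x\|=1$, and $\|z\|=t\leqslant1$, then
$$\sum_kM(|x_k+z_k|)\leqslant 1+C_pt^p.$$
By convexity, $\|x+z\|\leqslant 1+C_pt^p$. Thus for some $C$ we have $\|x+z\|^p\leqslant\|x\|^p+C\|z\|^p$ for all disjointly supported $x,z$. It follows that the basis is shrinking and that \eqref{smooth} holds. So $X$ has Szlenk power type one and $X^{**}=\ell_M$. Since $M(t)=O(t^p)$ for all $p$, the function $M$ fails the $\Delta_2$ condition at zero, and $X$ contains $c_0$ \cite[Section 4.a]{LT}.

Let $Y$ be Lipschitz isomorphic to $X$. By Theorem \ref{tool}, there are operators $S:Y\to X$ and $J:X\to Y$ with $JS=I_Y$. Also $Y$ contains $X$, so $Y\approx Y\oplus c_0$. Let $(T_t)$ be the family in Lemma \ref{derivative}, and put
$$w_{m,k}(t)=\|\pi_m^*T_tS^*e_k^*\|,\qquad \varphi_{m,N}(t)=\bigl\|(w_{m,k}(t))_{k>N}\bigr\|_{\ell_M}.$$
Choose a finite set $F_m\subset 2B_{\pi_mX}$ whose convex hull contains $B_{\pi_mX}$. Then
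$$w_{m,k}(t)\leqslant\max_{x\in F_m}|(S^{**}T_t^*x)_k|,$$
and each $S^{**}T_t^*x$ with $x\in F_m$ has norm at most $C_2=2L\|S\|$ in $\ell_M$. Hence $\sum_kM(w_{m,k}(t)/C_2)\leqslant|F_m|$. Therefore each $\varphi_{m,N}$ is a bounded, measurable function, and
\begin{equation}\label{tail}
\lim_N\varphi_{m,N}(t)\leqslant C_2\qquad\text{for all }m\text{ and }t.
\end{equation}
Apply Lemma \ref{derivative} with $\mathcal{F}=\{\varphi_{m,N}:m,N\in\nn\}$, and let $\Pi=I-TR$.

Let $\gamma_1$ denote the norm of factorization through an $L_1$-space. The operator $\pi_m^*T_tS^*(I-\pi_N^*)$ is the composition of the map $x^*\mapsto(x^*(e_k)w_{m,k}(t))_{k>N}\in\ell_1$ with a contraction. Its $\gamma_1$ norm is thus at most $\varphi_{m,N}(t)$. For $H=J\pi_NS$ we have $I-H^*=S^*(I-\pi_N^*)J^*$. Lemma \ref{derivative}$(ii)$ gives
$$\pi_m^*(I-TH^*R)\pi_m^*=\lim_j\E\bigl[\pi_m^*T_{\tau_j}S^*(I-\pi_N^*)J^*B_j^*\pi_m^*\bigr]$$
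in a finite dimensional space of operators. By Lemma \ref{derivative}$(iii)$, this operator has $\gamma_1$ norm at most $2L\|J\|\varphi_{m,N}(t_0)$. Letting $N\to\infty$ and using \eqref{tail}, we obtain
$$\gamma_1(\pi_m^*\Pi\pi_m^*)\leqslant 2L\|J\|C_2\qquad\text{for all }m.$$

An ultraproduct of $L_1$-spaces is an $L_1$-space. Taking the ultraproduct of these factorizations, followed by the $w^*$-limit in $X^*$, we see that $\Pi$ factors through an $L_1$-space. Since $\Pi$ is a projection, Proposition \ref{facts}$(v)$ shows that its range is finite dimensional or isomorphic to $\ell_1$. So $\Pi=UV$ for some operators $V:X^*\to c_0^*$ and $U:c_0^*\to X^*$.

Apply Lemma \ref{linear} to $X\oplus Y\oplus c_0$ and $\{T,R,U,V\}$. The projection $P=\hat{\Pi}=\hat{V}\hat{U}$ in \eqref{split} factors through $c_0$. By Proposition \ref{facts}$(vi)$, $c_0\oplus A\approx c_0$. Hence
$$X\approx Y\oplus A\approx Y\oplus c_0\oplus A\approx Y\oplus c_0\approx Y,$$
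which proves the theorem.

\section{Differentiation necessities}\label{diff}

We use the null sets of Lindenstrauss and Preiss \cite{LP}. Let $\Gamma(X)$ be the space of continuous maps $\gamma:\Omega\to X$ with continuous partial derivatives $D_i\gamma$. It is a Fr\'echet space under the norms
$$\|\gamma\|_{\leqslant k}=\sup_t\max\{\|\gamma(t)\|,\|D_1\gamma(t)\|,\ldots,\|D_k\gamma(t)\|\}.$$
A Borel set $N\subset X$ is \emph{$\Gamma$-null} if $\mu(\gamma^{-1}(N))=0$ for residually many $\gamma$. Subsets of such sets are also called $\Gamma$-null. The following statements are Corollary 2.3, Theorem 2.5, and Corollary 3.12 of \cite{LP}.

\begin{theorem}[Lindenstrauss-Preiss]\label{LP}
Let $X$ be separable.
\begin{enumerate}[(i)]
\item For residually many $\gamma\in\Gamma(X)$, the vectors $D_i\gamma(t)$, $i\in\nn$, have dense span in $X$ for every $t\in\Omega$.
\item Every Lipschitz map from $X$ into a space with the Radon-Nikod\'ym property is G\^ateaux differentiable outside a $\Gamma$-null set.
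\item If $X^*$ is separable and every porous subset of $X$ is $\Gamma$-null, then every Lipschitz function $X\to\rr$ is Fr\'echet differentiable outside a $\Gamma$-null set.
\end{enumerate}
\end{theorem}

Here $E\subset X$ is \emph{porous} if there is $0<c<1$ such that for each $x\in E$ there are non-zero $u_n\to0$ with $\dist(x+u_n,E)\geqslant c\|u_n\|$.

\begin{lemma}\label{porous}
If $X$ has Szlenk power type one, then every porous subset of $X$ is $\Gamma$-null.
\end{lemma}

For subspaces of $c_0$, which is the case needed for Theorem \ref{main}, this is proved in \cite[Section 4]{LP}. Closely related results under smoothness hypotheses are in \cite[Chapter 10]{LPT}. We claim no novelty for the lemma, but we give a proof by the method of \cite{LP} in the last section.

In this section and the next, $X$, $Y$, $f$, and $L$ are as in Lemma \ref{derivative}, and $g=f^{-1}$. Both $X^*$ and $Y^*$ are separable. Let $\mathcal{D}$ be the set of points of $X$ at which $y^*\circ f$ is Fr\'echet differentiable for every $y^*\in Y^*$. Since $y^*\circ f$ is $L\|y^*\|$-Lipschitz, it is enough to test a countable dense set of functionals. Thus $X\setminus\mathcal{D}$ is $\Gamma$-null. Fix $\gamma\in\Gamma(X)$ which satisfies Theorem \ref{LP}$(i)$ and has $\gamma(t)\in\mathcal{D}$ for almost every $t$. Define
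$$T_ty^*=(y^*\circ f)'(\gamma(t))$$
if $\gamma(t)\in\mathcal{D}$, and $T_t=0$ otherwise. This is a measurable family of operators of norm at most $L$.

We smooth $g$ in the standard way, as in \cite{GK}. Fix $(v_i)\subset Y$ with dense span and $\sum\|v_i\|\leqslant1$. For $s\in\Omega$ let $\eta(s)=\sum s_iv_i$, and for $r>0$ let
$$g_r(y)=\int g(y+r\eta(s))\,d\mu(s).$$
Then $g_r$ is $L$-Lipschitz and $\|g_r-g\|\leqslant Lr$ everywhere. Its derivative in the direction $v_i$ is
\begin{equation}\label{difference}
\frac1r\int\bigl[g(y+r\eta(s)+r(1-s_i)v_i)-g(y+r\eta(s)-rs_iv_i)\bigr]\,d\mu(s),
\end{equation}
which is continuous in $y$. It follows that $g_r$ is everywhere G\^ateaux differentiable, that $\|g_r'(y)\|\leqslant L$, and that $y\mapsto g_r'(y)$ is strongly continuous.

\begin{lemma}\label{inverse}
Let $x\in\mathcal{D}$, $y^*\in Y^*$, and $x^*=(y^*\circ f)'(x)$. If $\|y_r-f(x)\|=O(r)$, then $g_r'(y_r)^*x^*\underset{w^*}{\to}y^*$ as $r\to0$.
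\end{lemma}

\begin{proof}
Let $\psi=x^*\circ g-y^*$. For $y=f(z)$,
$$\psi(y)-\psi(f(x))=x^*(z-x)-y^*(f(z)-f(x))=o(\|z-x\|)=o(\|y-f(x)\|).$$
By \eqref{difference}, $x^*(g_r'(y_r)v_i)-y^*(v_i)$ is $1/r$ times an average of differences of values of $\psi$ at points within $O(r)$ of $f(x)$. So it tends to $0$. The $v_i$ have dense span, and the lemma follows.
\end{proof}

The operator $T_t^*$ may map $X$ outside $Y$. The next lemma shows that this defect disappears on integration.

\begin{lemma}\label{integral}
There is an operator $\mathbb{T}:L_1(\Omega,X)\to Y$ such that
$$\langle y^*,\mathbb{T}u\rangle=\int\langle T_ty^*,u(t)\rangle\,d\mu(t)\qquad(y^*\in Y^*).$$
\end{lemma}

\begin{proof}
The formula defines an operator into $Y^{**}$. Let $k\geqslant i$, and let $w$ be a $C^1$ function of the first $k$ variables with compact support in $(0,1)^k$. The function $y^*\circ f\circ\gamma$ is Lipschitz in $t_i$, with derivative $\langle T_ty^*,D_i\gamma(t)\rangle$ almost everywhere. Integration by parts gives
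$$\mathbb{T}(wD_i\gamma)=-\int(D_iw)\,(f\circ\gamma)\,d\mu\in Y.$$
It remains to see that the functions $wD_i\gamma$ have dense span in $L_1(\Omega,X)$. If $h\in L_\infty(\Omega,X^*)=L_1(\Omega,X)^*$ annihilates them, then $\langle h(t),D_i\gamma(t)\rangle=0$ for all $i$ and almost every $t$. By the choice of $\gamma$, $h=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{derivative}]
Partition $\Omega$ by dividing each of the first $j$ coordinate intervals into $2^j$ equal parts. Let $Q_j$ denote the cell which contains $t_0$. By the martingale convergence theorem and separability, we may choose $t_0$ such that the average of each $\varphi\in\mathcal{F}$ over $Q_j$ tends to $\varphi(t_0)$ and, with $T=T_{t_0}$,
\begin{equation}\label{lebesgue}
\frac{1}{\mu(Q_j)}\int_{Q_j}\|T_ty^*-Ty^*\|\,d\mu(t)\to0\qquad(y^*\in Y^*).
\end{equation}

Fix $j$, and let $0<r<1/j$ satisfy $(1-r)^{-j}\leqslant2$. Let $t,s$ be independent and uniformly distributed in $Q_j$. Let $\tau\in Q_j$ have $i^{th}$ coordinate $(1-r)t_i+rs_i$ for $i\leqslant j$, and $t_i$ for $i>j$. The law of $\tau$ has density at most $2$ with respect to the uniform law on $Q_j$. This will give $(iii)$. Put
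$$F(t)=\E_sf(\gamma(\tau)),\qquad B=g_r'(F(t)).$$
The value $F(t)$ is the average of $f\circ\gamma$ over a box in the first $j$ variables, and this box is translated as $t$ varies. So $F$ is $C^1$ in these variables. For $i\leqslant j$ and almost every $t$, differentiation under the integral gives
$$\langle y^*,D_iF(t)\rangle=(1-r)\E_s\langle T_\tau y^*,D_i\gamma(\tau)\rangle\qquad(y^*\in Y^*).$$
The chain rule applies to the Lipschitz, G\^ateaux differentiable map $g_r$. Taking $y^*=B^*x^*$, we get
\begin{equation}\label{chain}
\langle x^*,\E D_i(g_r\circ F)(t)\rangle=(1-r)\E\langle T_\tau B^*x^*,D_i\gamma(\tau)\rangle.
\end{equation}

Keep $j$ fixed and let $r\to0$. We have $\|F-f\circ\gamma\|=O(r)$ uniformly, so $g_r\circ F\to\gamma$ uniformly. Integrating first in $t_i$ shows that
\begin{equation}\label{first}
\|\E D_i(g_r\circ F)(t)-\E D_i\gamma(t)\|\to0.
\end{equation}
Let $(y_l^*)$ be dense in $Y^*$. Lemma \ref{inverse} and dominated convergence give
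\begin{equation}\label{second}
|\E\langle T_ty_l^*,Bv_i\rangle-y_l^*(v_i)|\to0.
\end{equation}
Choose $r=r_j$ so small that the quantities in \eqref{first} and \eqref{second} are less than $1/j$ for $i,l\leqslant j$. Let $(\tau_j,B_j)$ be the resulting pair.

Now let $j\to\infty$. We have $\sup_{t\in Q_j}\|D_i\gamma(t)-D_i\gamma(t_0)\|\to0$, and the vectors $D_i\gamma(t_0)$ have dense span. So \eqref{chain} and the choice of $r_j$ yield
\begin{equation}\label{identity}
\E[T_{\tau_j}B_j^*x^*]\underset{w^*}{\to}x^*\qquad(x^*\in X^*).
\end{equation}
Pass to a subsequence along which $Rx^*=w^*\text{-}\lim_j\E B_j^*x^*$ exists for every $x^*$. By \eqref{lebesgue} and the choice of $r_j$, $RT=I_{Y^*}$. Finally, let $H$ have finite rank. Then $\E\|(T_{\tau_j}-T)H^*\|\to0$ by \eqref{lebesgue} and the bound on the density of $\tau_j$. Also $H^*\E B_j^*x^*\to H^*Rx^*$ in norm. Thus $\E[T_{\tau_j}H^*B_j^*x^*]\to TH^*Rx^*$. Subtracting this from \eqref{identity} gives $(ii)$.
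\end{proof}

\begin{remark}
A reflexive space $X$ of Szlenk power type one is determined by its Lipschitz structure without any approximation hypothesis. This is a quick consequence of \cite{LP} and Lemma \ref{porous}. Indeed, $Y^*$ embeds into $X^*$, so $Y$ is reflexive and $f$ is G\^ateaux differentiable at some $x\in\mathcal{D}$. The derivative $f'(x)$ is an isomorphic embedding. Its adjoint is injective by Lemma \ref{inverse}, so $f'(x)$ is onto.
\end{remark}

\section{Proof of Theorem \ref{tool}}\label{prooftool}

Godefroy and Kalton \cite{GK} showed that the bounded approximation property is a Lipschitz invariant. We need a linear transfer of operators from $X$ to $Y$ which also respects strong convergence of adjoints.

Put $S_{k,t}=g_{1/k}'(f(\gamma(t)))$ and fix a free ultrafilter $\mathcal{V}$ on $\nn$. For $x^*\in X^*$, let $\rho(x^*)$ be the $w^*$-limit along $\mathcal{V}$ of the functions $t\mapsto S_{k,t}^*x^*$ in $L_\infty(\Omega,Y^*)=L_1(\Omega,Y)^*$. For a finite rank operator $Kx=\sum_ix_i^*(x)x_i$ on $X$, define $\Phi(K):Y\to Y$ by
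$$\Phi(K)y=\mathbb{T}\Bigl(\sum_i\langle\rho(x_i^*)(\cdot),y\rangle x_i\Bigr).$$
Lemma \ref{integral} ensures that the values lie in $Y$. Approximating each $\rho(x_i^*)$ in $L_1(\Omega,Y^*)$ by simple functions shows that $\Phi(K)$ is a norm limit of finite rank operators. By the definitions of $\rho$ and $\mathbb{T}$,
\begin{equation}\label{phi}
\langle y^*,\Phi(K)y\rangle=\lim_{k,\mathcal{V}}\int\langle K^*T_ty^*,S_{k,t}y\rangle\,d\mu(t).
\end{equation}
Hence $\Phi$ is well defined and linear, and $\|\Phi(K)\|\leqslant L^2\|K\|$. On the other hand, Lemma \ref{inverse} and dominated convergence give
$$\langle y^*,y\rangle=\lim_k\int\langle T_ty^*,S_{k,t}y\rangle\,d\mu(t).$$
Subtracting this from \eqref{phi}, we obtain
\begin{equation}\label{strong}
\|\Phi(K)^*y^*-y^*\|\leqslant L\int\|K^*T_ty^*-T_ty^*\|\,d\mu(t).
\end{equation}

Let $(K_n)$ be an unconditional approximating sequence on $X$. By \eqref{strong} and dominated convergence, $\Phi(K_n)^*\to I_{Y^*}$ strongly. In particular, $\Phi(K_n)y\to y$ weakly for every $y$. By Mazur's theorem and separability, there are successive convex blocks $H_n$ of $(\Phi(K_n))$ such that $H_n\to I_Y$ strongly, and still $H_n^*\to I_{Y^*}$ strongly. We may write $H_n=\sum_lc_{n,l}\Phi(\Delta_l)$, where $c_{n,l}\in[0,1]$ is non-decreasing in $n$. So a finite sum $\sum a_n(H_n-H_{n-1})$ with $|a_n|\leqslant1$ has the form $\Phi(\sum b_l\Delta_l)$ with $|b_l|\leqslant1$. These sums are therefore uniformly bounded. Replacing each $H_n$ by a finite rank operator within distance $2^{-n}$ gives an unconditional approximating sequence on $Y$.

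Lemma \ref{derivative} provides $T$ and $R$ with $RT=I_{Y^*}$. By Lemma \ref{linear} and \eqref{split}, $Y$ is isomorphic to a complemented subspace of $X$. In particular, $Y$ has Szlenk power type one. Exchanging the roles of $X$ and $Y$ completes the proof of Theorem \ref{tool}.

\section{Technical lemmata: the proofs of Lemmas \ref{linear} and \ref{porous}}\label{tech}

\begin{proof}[Proof of Lemma \ref{linear}]
$(i)$ This is a standard perturbation argument; compare \cite{Casazza}. Let $(V_l)$ be the given sequence on $Z_i$, and let $E\subset Z_i$ and $F\subset Z_i^*$ be finite dimensional. Choose finite rank projections $P,Q$ on $Z_i$ with $PZ_i=E$ and $Q^*Z_i^*=F$. The operator
$$V_l'=I-(I-Q)(I-V_l)(I-P)$$
has finite rank, it fixes $E$ pointwise, and its adjoint fixes $F$ pointwise. Moreover $\|V_l'-V_l\|\to0$, since $\|(I-V_l)P\|\to0$ and $\|Q(I-V_l)\|\to0$.

Applying this in each $Z_i$, choose $K_n$ recursively, within $2^{-n}$ of successive terms of the given sequence on $Z$. We require that for $l<n$ and $u\in\mathcal{U}$, the operator $K_n$ fix the range of $K_l$, and $K_n^*$ fix the ranges of $K_l^*$ and $uK_l^*$. This gives the stated identities. Unconditionality is preserved by passing to subsequences and by summable perturbations.

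$(ii)$ Call an operator $u$ on $Z^*$ \emph{triangular} if there is $p$ such that $\Delta_m^*u\Delta_n^*=0$ whenever $m>n+p$. In that case $u\Delta_n^*=\sum_{m\leqslant n+p}\Delta_m^*u\Delta_n^*$. It follows that the triangular operators form an algebra, and that they preserve the dense linear subspace
$$Z_0=\bigcup_nK_n^*Z^*=\{z^*:K_n^*z^*=z^*\text{ for some }n\}.$$
The members of $\mathcal{U}$ and the coordinate projections are triangular with $p=1$. So all members of $\mathcal{A}$ are triangular.

Let $C$ be the unconditional constant of $(K_n)$. Averaging over independent signs,
$$\sum_{n\leqslant N}\Delta_{n-k}^*u\Delta_n^*=\E\Bigl[\Bigl(\sum_{n\leqslant N}\ee_n\Delta_{n-k}^*\Bigr)u\Bigl(\sum_{n\leqslant N}\ee_n\Delta_n^*\Bigr)\Bigr].$$
Thus the partial sums of $\sum_nu_{n-k,n}$ have norm at most $C^2\|u\|$. They are eventually constant at each point of the dense set $\cup_nK_nZ$, so the series converges strongly. In particular, $V=\sum_n\Delta_n\Delta_{n+1}$ is an operator on $Z$. Choose $0<\lambda<1$ such that $c=\lambda+\lambda^{-1}-2$ satisfies $c\|V\|<1$, and put $W=(I+cV)^{-1}$. Then \eqref{hat} converges as asserted. The operator $W$ commutes with every $K_n$ and with the coordinate projections, so $W^*$ preserves $Z_0$.

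On $Z_0$ define the linear maps
$$G=\sum_n\lambda^n\Delta_n^*,\qquad G'=\sum_n\lambda^{-n}\Delta_n^*.$$
The sums are finite at each point. The $\Delta_n$ commute, and $\Delta_m\Delta_n=0$ for $|m-n|\geqslant2$. Therefore, on $Z_0$,
$$I=\sum_n(\Delta_n^*)^2+2V^*,\qquad GG'=G'G=\sum_n(\Delta_n^*)^2+(\lambda+\lambda^{-1})V^*=I+cV^*.$$
Hence $G$ is a bijection of $Z_0$ with inverse $W^*G'$. For $u\in\mathcal{A}$ we now have, on $Z_0$,
$$G^{-1}uG=W^*\sum_{m,n}\lambda^{n-m}\Delta_m^*u\Delta_n^*=\hat{u}^*.$$
Conjugation by $G$ is multiplicative and fixes the coordinate projections. Since $Z_0$ is dense, the same is true of $u\mapsto\hat{u}^*$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{porous}]
Let $E$ be porous with constant $c$. Let $(x_i^*)$ be dense in $X^*$, and put $X_j=\cap_{i\leqslant j}\ker x_i^*$. Let $O_j$ be the open set of those $x\in X$ for which some $z\in X_j$ satisfies
$$\|z\|<1/j\quad\text{and}\quad\dist(x+z,E)>c\|z\|/8.$$
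Put $E_j=E\setminus O_j$ and $N=\overline{E}\cap\bigcap_jO_j$. Then $E\subset N\cup\bigcup_jE_j$.

We first show that $E_j$ is $\Gamma$-null. Let $x\in E_j$. Take $r_n\downarrow0$ and unit vectors $w_n$ with $\dist(x+r_nw_n,E)\geqslant cr_n$. Since $X/X_j$ is finite dimensional, after passing to a subsequence there are a unit vector $v$ and $z_n\in X_j$ with $\|w_n-v-z_n\|\leqslant c/4$. Note that $\|z_n\|\leqslant3$. Suppose that $3r_n<1/j$ and that some $x'\in E_j$ is within $cr_n/4$ of $x+r_nv$. Then
$$\dist(x+r_nw_n,E)\leqslant cr_n/2+\dist(x'+r_nz_n,E)\leqslant 7cr_n/8,$$
a contradiction. So $\dist(x+r_nv,E_j)\geqslant cr_n/4$ for large $n$. The function $\dist(\cdot,E_j)$ has a minimum at $x$, and so it is not G\^ateaux differentiable there. By Theorem \ref{LP}$(ii)$, $E_j$ is $\Gamma$-null.

Suppose now that the Borel set $N$ is not $\Gamma$-null. For $\gamma\in\Gamma(X)$ write
$$a(\gamma)=\mu(\gamma^{-1}(\overline{E})),\qquad b(\gamma)=\mu(\gamma^{-1}(N)).$$
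The function $a$ is upper semicontinuous. Let $\Gamma_k$ consist of the $\gamma$ which depend only on the first $k$ variables. The union of the $\Gamma_k$ is dense in $\Gamma(X)$. Since $\{b>0\}$ is not meager, there are $\alpha,\ee>0$, $k\in\nn$, and $\gamma_0\in\Gamma_k$ such that $\{b>\alpha\}$ is dense in
$$\mathcal{O}=\{\gamma:\|\gamma-\gamma_0\|_{\leqslant k}<\ee\}.$$
Let $p=k+1$ and pass to an equivalent norm satisfying \eqref{smooth}, decreasing $\ee$ if necessary. For some $0<c_1<1$, every $x\in N$ admits arbitrarily small non-zero $z$ in each $X_j$ with $\dist(x+z,E)>c_1\|z\|$. Every bounded sequence $z_j\in X_j$ is weakly null. So after increasing $C$, for each compact $K\subset X$ and each $\tau>0$ there is $j$ such that
\begin{equation}\label{compact}
\|x+z\|^p\leqslant\|x\|^p+C\tau^p\qquad(x\in K,\ z\in X_j,\ \|z\|\leqslant\tau).
\end{equation}
Let $L_0\geqslant1$ be a common Lipschitz constant of the members of $\mathcal{O}\cap\Gamma_k$, regarded as maps on $[0,1]^k$ with the maximum metric. Put $\kappa=\frac12(c_1/3L_0)^k$.

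\begin{claim}\label{bump}
Given $\gamma\in\mathcal{O}\cap\Gamma_k$, $j\in\nn$, $0<\tau<1$, and $\eta>0$, there is $\gamma'\in\Gamma_k$ such that $\gamma'-\gamma$ takes values in $X_j$, $\|\gamma'-\gamma\|_{\leqslant k}\leqslant\tau$, and $a(\gamma')\leqslant a(\gamma)-\kappa\tau^kb(\gamma)+\eta$.
\end{claim}

Choose a relatively open set $O\supset\gamma^{-1}(\overline{E})$ in $[0,1]^k$ of measure at most $a(\gamma)+\eta$. By Vitali's theorem, there are finitely many disjoint cubes in $O\cap(0,1)^k$, of total measure at least $b(\gamma)/2$, with centers $t^i\in\gamma^{-1}(N)$ and half-sides $r_i=3\|z_i\|/\tau$, where $z_i\in X_j$ and $\dist(\gamma(t^i)+z_i,E)>c_1\|z_i\|$. Let $\psi:\rr^k\to[0,1]$ be a $C^1$ function supported in $(-1,1)^k$, equal to $1$ on $[-\frac12,\frac12]^k$, with partial derivatives bounded by $3$. Put
$$\gamma'(t)=\gamma(t)+\sum_i\psi\bigl((t-t^i)/r_i\bigr)z_i.$$
Then $\|\gamma'-\gamma\|_{\leqslant k}\leqslant\tau$. The map $\gamma'$ avoids $\overline{E}$ outside $O$, and also on the cube with center $t^i$ and half-side $c_1\|z_i\|/L_0=c_1\tau r_i/3L_0$. These small cubes have total measure at least $\kappa\tau^kb(\gamma)$, which proves the claim.

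Put $\delta=\kappa\alpha\tau^k$ and $m=\lfloor2/\delta\rfloor+1$. Since $p>k$, we may fix $\tau$ so small that $2Cm\tau^p<\ee^p$. We construct $\gamma_i\in\mathcal{O}\cap\Gamma_k$, $0\leqslant i\leqslant m$, such that
$$\|\gamma_i-\gamma_0\|_{\leqslant k}^p\leqslant2Ci\tau^p,\qquad a(\gamma_i)\leqslant1-i\delta/2.$$
Given $\gamma_i$ with $i<m$, choose $\gamma$ near it such that
$$b(\gamma)>\alpha,\qquad a(\gamma)\leqslant a(\gamma_i)+\delta/4,\qquad\|\gamma-\gamma_0\|_{\leqslant k}^p\leqslant(2i+1)C\tau^p.$$
By Fubini's theorem, we can freeze the variables after the $k^{th}$ to obtain $\bar{\gamma}\in\Gamma_k$ with
$$a(\bar{\gamma})-\kappa\tau^kb(\bar{\gamma})\leqslant a(\gamma)-\kappa\tau^kb(\gamma)\leqslant a(\gamma_i)-3\delta/4.$$
Freezing does not increase the distance to $\gamma_0$. Take $j$ as in \eqref{compact} for the set of values of $\bar{\gamma}-\gamma_0$ and of its first $k$ partial derivatives. Claim \ref{bump}, applied to $\bar{\gamma}$ with $\eta=\delta/4$, produces $\gamma_{i+1}$.

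We arrive at $a(\gamma_m)<0$, which is impossible. Thus $N$ is $\Gamma$-null, and so is $E$.
\end{proof}

\end{document}
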